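\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\bigskip\noindent{\it #1}\medskip}

\begin{document}
\allowdisplaybreaks

\title{Doubly warped Einstein metrics on products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $p,q\geq 2$. We show that $S^{p+1}\times S^q$ carries an $SO(p+1)\times SO(q+1)$-invariant Einstein
  metric other than the product of round spheres if and only if $p+q\leq 8$ or $(p,q)\in\{(2,7),(2,8)\}$.
  Existence was known for $p+q\leq 8$ and for $(2,7)$. We prove uniqueness for all pairs outside this list,
  and we construct a new Einstein metric on $S^3\times S^8$, where numerical experiments had suggested that
  there is none. The factor $S^q$ may be replaced by any closed Einstein manifold of positive scalar curvature.
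\end{abstract}

\maketitle

\section{Introduction}

Let $p,q\geq 2$, $n:=p+q$, and let $(M,g_M)$ be a closed connected $q$-manifold with
$\mathrm{Ric}=(q-1)g_M$. This paper deals with Einstein metrics on $S^{p+1}\times M$ of the form
\begin{equation}\label{metric}
  g=dt^2+a(t)^2g_{S^p}+b(t)^2g_M,\qquad 0\leq t\leq T.
\end{equation}
For $M=S^q$ these are the $SO(p+1)\times SO(q+1)$-invariant Einstein metrics. The Einstein constant is
positive, as one sees at a maximum of $b$, and we normalize it to be $n$. We are thus looking for positive
solutions on $(0,T)$ of the system
\begin{equation}\label{ODE}
\begin{gathered}
  \frac{a''}{a}+(p-1)\frac{a'^2-1}{a^2}+q\frac{a'b'}{ab}=-n,\qquad
  \frac{b''}{b}+(q-1)\frac{b'^2-1}{b^2}+p\frac{a'b'}{ab}=-n,\\
  p\frac{a''}{a}+q\frac{b''}{b}=-n
\end{gathered}
\end{equation}
with the boundary conditions
\begin{align}
  &a(0)=0,\quad a'(0)=1,\quad b(0)=b_0>0,\quad b'(0)=0, \label{left}\\
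  &a(T)=0,\quad a'(T)=-1,\quad b(T)>0,\quad b'(T)=0. \label{right}
\end{align}
One solution is always present, namely the Riemannian product
$$
  a(t)=\sqrt{p/n}\,\sin\big(\sqrt{n/p}\,t\big),\qquad b(t)=b_*:=\sqrt{(q-1)/n}.
$$
\medskip

The question whether there are others goes back to B\"ohm \cite{Bo1}. For $n\leq 8$ he found infinitely many,
and he obtained the first inhomogeneous Einstein metrics on spheres from the same equations with a different
condition at $t=T$. His solutions oscillate around a singular cone solution, and this oscillation is absent for
$n\geq 9$. Still, further examples have appeared in recent years. Nienhaus and Wink \cite{NW} treated $S^{10}$
by estimating the rotation of solutions around the cone. Buttsworth and Hodgkinson \cite{BH} and Wang \cite{Wa}
gave computer-assisted constructions on $S^{11}$, $S^{12}$ and $S^{13}$. On products, the numerical study in
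\cite{NW} for $n=9$ indicated one example, on $S^3\times S^7$, whose existence was then proved by
Wang \cite{Wa} and by Huang \cite{Hu}. Wang also reports that his experiments suggest there are no examples in
dimensions $\geq 10$ beyond those he lists. To our knowledge the product solution has not been shown to be
unique for any pair $p,q\geq 2$. The obstructions of B\"ohm \cite{Bo2} and Chi \cite{Ch}, the latter based on
barriers in phase space, exclude all invariant Einstein metrics of a given form and so cannot apply here.
\medskip

Our purpose is to decide the question for every pair $(p,q)$. Part of our argument resembles the work of Mandel
\cite[Theorem 3]{Ma} on repulsive Schr\"odinger systems on the line. He uses the vanishing of the Hamiltonian
to show that every critical point of a weighted product $u^\omega v$ of the two unknowns is a strict local
minimum, and this rules out solutions. The system \eqref{ODE} is also a Hamiltonian system with two degrees of
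freedom on its zero energy level. We consider the products $b^lk$, where $k$ is the normalized
difference of the two radial curvatures. At a critical point of $b^lk$ the second derivative is an explicit
quadratic expression in $a'/a$ and $b'/b$. For most pairs $(p,q)$ its sign limits the oscillation of $a/b$ once
$l$ is allowed to vary along the solution. This gives our first result.

\begin{thm}\label{thm1}
  Let $p,q\geq 2$, $p+q\geq 9$ and $(p,q)\notin\{(2,7),(2,8)\}$. Then the Riemannian product is the only
  solution of \eqref{ODE}, \eqref{left}, \eqref{right}.
\end{thm}

For $(p,q)=(2,8)$ the sign is reversed: the relevant critical points of $b^8k$ are strict local maxima. This
forces an additional oscillation and produces a solution.

\begin{thm}\label{thm2}
  Let $(p,q)=(2,8)$. Then $S^3\times M^8$ carries an Einstein metric of the form \eqref{metric} which is
  symmetric under $t\mapsto T-t$ and has holonomy algebra $\mathfrak{so}(11)$. In particular it is not a
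  Riemannian product.
\end{thm}

Together with the known examples we arrive at a complete answer.

\begin{cor}\label{cor1}
  Let $p,q\geq 2$. There is an Einstein metric of the form \eqref{metric} on $S^{p+1}\times M$ with
  nonconstant $b$ if and only if $p+q\leq 8$ or $(p,q)\in\{(2,7),(2,8)\}$.
\end{cor}

\begin{rem}
\begin{itemize}
  \item[(i)] For products of spheres, Theorem \ref{thm1} proves the expectation of \cite{NW,Wa} for all pairs
  but one, and Theorem \ref{thm2} disproves the expectation of \cite{Wa} for that pair. The last dimension with
  an example is $11$.
  \item[(ii)] No symmetry under $t\mapsto T-t$ is assumed in Theorem \ref{thm1}.
  \item[(iii)] The proofs need no computer. The only numerical input is the sum of twelve terms of a
  hypergeometric series, which enters for $(p,q)=(2,9)$.
  \item[(iv)] We do not determine the number of solutions for $(2,7)$ and $(2,8)$, and we do not treat the
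  boundary value problem for the sphere $S^{n+1}$.
\end{itemize}
\end{rem}

\section{Notations and conventions}

For a solution of \eqref{ODE} we put
$$
  A:=\frac{a'}{a},\quad B:=\frac{b'}{b},\quad D:=A-B,\quad H:=pA+qB,\quad h:=\frac Hn,\quad N:=1+AB.
$$
Given the first two equations in \eqref{ODE}, the third is equivalent to the zero energy identity
\begin{equation}\label{energy}
  \frac{pq}{n}D^2+\frac{p(p-1)}{a^2}+\frac{q(q-1)}{b^2}=n(n-1)(1+h^2).
\end{equation}
It allows us to define a function $k$ by $-a''/a=1+qk$ and $-b''/b=1-pk$. The first equation in \eqref{ODE} then
reads $(p-1)(1-a'^2)/a^2=n-1-qk+qAB$. Differentiating it, we obtain the closed system
\begin{equation}\label{ABk}
  A'=-A^2-1-qk,\qquad B'=-B^2-1+pk,\qquad k'=ND-Hk.
\end{equation}
The following formulas are direct consequences of \eqref{ABk}:
\begin{gather}
  h'=-1-h^2-\frac{pq}{n^2}D^2,\quad D'=-(A+B)D-nk,\quad N'=-(A+B)N+(pA-qB)k, \label{hDN}\\
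  (a^pb^qk)'=a^pb^qND,\qquad (a^{p+2}b^{q+2}k')'=-4n\,a^{p+2}b^{q+2}ABk, \label{kint}\\
  \big(a^{p+1}(N-pk)\big)'=(p-1)a^{p+1}B(N+qk). \label{Uint}
\end{gather}
Where $k\neq 0$, the function $Z:=-k'/k=H-ND/k$ satisfies
\begin{equation}\label{Z}
  Z'=Z^2-(H+2A+2B)Z+4nAB.
\end{equation}
Both $(k,D)$ and $(k,N)$ solve homogeneous linear systems. In particular, \eqref{left} implies that $k$ and $D$
have no common zero, so all zeros of $D$ are simple. Reversing time changes the signs of $A,B,D,H$ and
preserves $k,N$.
\medskip

By \cite[Theorem 2.3]{Bo1}, for every $b_0>0$ the problem \eqref{ODE}, \eqref{left} has a unique solution. It
depends continuously on $b_0$ and defines a smooth metric near $t=0$, with $a$ odd and $b$ even. We have
$$
  (p+1)B'(0)=(q-1)b_0^{-2}-n,\qquad pk(0)=1+B'(0),
$$
and $b_0=b_*$ gives the product. By \eqref{energy} and \eqref{hDN} the solution exists beyond the unique zero of
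$H$, which we denote by $t_m$. A solution is called {\it closed} if it also satisfies \eqref{right}.

Our comparison arguments all have the same form. A function that is positive at the beginning of an interval
stays positive if its derivative would be positive at a first zero. We refer to such a first zero as a
{\it contact}.

\section{Proof of Theorem \ref{thm1}}

The proof has six steps. In the first we reduce the theorem to the claim that $D$ vanishes at most once
before $H$ does. In the second we introduce comparison functions coming from the linearization at the cone
solution. The third and fourth steps bound $H$ at the first zero of $D$, and the last two steps show that this
bound leaves no room for a second zero.

\step{Step 1: Reduction to a statement about the zeros of $D$}

The first proposition holds for all $p,q\geq 2$.

\begin{prop}\label{signs}
\begin{itemize}
  \item[(i)] Every closed solution satisfies $N>0$ on $(0,T)$.
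  \item[(ii)] Every closed solution with $b_0>b_*$ satisfies $B<0<A$ on $(0,t_m]$.
  \item[(iii)] If $b_0<b_*$, then $D$ has a first zero $t_1<t_m$, and on $(0,t_1]$ we have $B>0$, $k'<0$ and
  $0<pk<N$.
\end{itemize}
\end{prop}
\begin{proof}
  (i) Suppose $N(t_*)\leq 0$. Reversing time if necessary, we may assume $kA\leq 0$ at $t_*$. Let $s$ be the
  sign of $A(t_*)$. As long as $AB<0$, both $D$ and $pA-qB$ have the sign $s$. By \eqref{hDN} and \eqref{kint}
  the derivative of each of the functions $-abN$ and $-sa^pb^qk$ is then a positive multiple of the other. Both
  are nonnegative at $t_*$. Hence they are nondecreasing, and $AB\leq -1$ persists up to $T$. Both vanish at
  $T$, so $N(t_*)=k(t_*)=0$ and therefore $N\equiv 0$. But $N=1$ at a maximum of $a$.

  (ii), (iii) Let $(0,t_*)$ be the largest interval on which $A>0$, $D>0$ and $B\neq 0$. There $B$ has the sign
  of $b_*-b_0$, and $N>0$. By \eqref{kint}, on $(0,t_*]$ we have $k>0$, and $k'$ is nonzero with the sign
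  opposite to that of $b_*-b_0$. If $B(t_*)=0$, then \eqref{ABk} gives $k'(t_*)=-A(t_*)B'(t_*)$, which vanishes
  or has the sign of $b_*-b_0$. Thus $B(t_*)\neq 0$. In case (ii) it follows that $A(t_*)=0$ and $H(t_*)<0$. In
  case (iii) it follows that $D(t_*)=0$ and $H(t_*)>0$, and \eqref{Uint} yields $pk<N$.
\end{proof}

Steps 2--6 are devoted to the following statement.

\begin{prop}\label{key}
  Let $p,q$ be as in Theorem \ref{thm1}. For a closed solution with $b_0<b_*$, the point $t_1$ is the only
  zero of $D$ in $(0,t_m]$.
\end{prop}

Let us see why it implies the theorem. A closed solution other than the product has $b(0),b(T)\neq b_*$. By
Propositions \ref{signs} and \ref{key}, $D(t_m)$ has the sign of $b(0)-b_*$. Reversing time, we see that it also
has the sign of $b_*-b(T)$. So we may assume $b(0)<b_*<b(T)$. Then $A<0<B$ on $[t_m,T)$, and $D<0$ on
$(t_1,T)$. On $(t_1,t_m]$ we have $B>h\geq 0$, so that $B>0$ on all of $(0,T)$. By \eqref{kint} the function
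$a^pb^qk$ increases on $(0,t_1)$ and decreases on $(t_1,T)$. It vanishes at both ends, whence $k>0$. Now
\eqref{Uint} shows that $a^{p+1}(N-pk)$ is strictly increasing, although it vanishes at $0$ and at $T$. This is
a contradiction.

\step{Step 2: Comparison functions}

On the cone solution one has $A=B=x:=\cot t$, and \eqref{Z} becomes the Riccati equation
\begin{equation}\label{R}
  -(1+x^2)z'(x)=(z-nx)(z-4x).
\end{equation}
We call $z$ a {\it comparison function of range $x_1$} if it is analytic on $[0,x_1]$ except for a simple pole
at some $x_0\in(0,x_1)$, satisfies \eqref{R} with $\geq$ in place of $=$, and
$$
  z\leq 0\quad\text{on }[0,x_0),\qquad z>nx\quad\text{on }(x_0,x_1).
$$
For every $x_0'\in(0,x_0)$, the solution $\tilde z$ of \eqref{R} with a pole at $x_0'$ then satisfies
\begin{equation}\label{ztilde}
  \tilde z<0\quad\text{on }[0,x_0'),\qquad \tilde z(x)\to-\infty\quad\text{as }x\uparrow x_0'.
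\end{equation}
Indeed, $\tilde z$ is decreasing where it is negative, and it stays strictly below $z$ to the left of $x_0'$.

For $z=\lambda x^3/(u-u_0)$ with $u:=x^2$, the left side of \eqref{R} minus the right side equals
$uQ(u)/(u-u_0)^2$, where
\begin{equation}\label{Q}
  Q(u)=\lambda(3u_0-u)(1+u)-\big(nu_0-(n-\lambda)u\big)\big(4u_0+(\lambda-4)u\big).
\end{equation}
Moreover $z>nx$ for $u_0<u<nu_0/(n-\lambda)$. We use two choices:
\begin{align*}
  \lambda=6,\ u_0=\frac{9}{2n}:&\qquad Q=(n-9)\Big(\frac{3u}{n}+2u^2\Big),\\
  \lambda=7,\ u_0=\frac{14}{3n}:&\qquad Q=\frac{98}{9n}-\frac{7(n+14)}{3n}u+(3n-28)u^2.
\end{align*}
The second polynomial is nonnegative if $(n+14)^2\leq 8n(3n-28)$, which holds for $n\geq 12$. So there are
comparison functions with the ranges
\begin{equation}\label{ranges}
  x_1^2=\frac{9}{2(n-6)}\quad(n\geq 9),\qquad\qquad x_1^2=\frac{14}{3(n-7)}\quad(n\geq 12).
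\end{equation}

\step{Step 3: The first zero of $D$}

Let $b_0<b_*$. We write $h_1:=h(t_1)$, $k_1:=k(t_1)$, $y:=pk/N$ and $y_1:=y(t_1)\in(0,1)$.

\begin{prop}\label{first}
\begin{itemize}
  \item[(i)] If $p\geq 3$ and $n\geq 9$, then $h_1^2<\frac{3}{n-7}$.
  \item[(ii)] If $p>q$ and $n\geq 9$, then $h_1^2<\frac{9}{2(n-6)(1+y_1)}$.
  \item[(iii)] If $p=2$ and $n\geq 12$, then $h_1^2<\frac{14}{3(n-7)}$.
  \item[(iv)] If $p=2$ and $n=11$, then there is a comparison function of range $x_1>h_1$.
\end{itemize}
\end{prop}

In view of \eqref{ranges}, each pair in Theorem \ref{thm1} therefore has a comparison function of range
$x_1>h_1$. We prove (i)--(iii) here and (iv) in Step 4. Put $\eps:=1/n$, $\theta:=1/p$ and, on $(0,t_1]$,
$$
  \xi:=\frac{pD}{nB},\qquad m:=\frac{1}{nB^2},\qquad j:=1-\frac{Z}{nB}.
$$
Thus $b^lk$ has a critical point exactly where $j=1-l/n$, and the sign of $j'$ decides its type. One has
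$$
  H-Z=nB(\xi+j),\qquad N=\frac{m+\eps+\theta\xi}{m},\qquad y=\frac{\xi}{\xi+j}\quad\text{on }(0,t_1).
$$
So $j>0$ on $(0,t_1)$ by Proposition \ref{signs}(iii), and $j(t_1)=0$. Let a dot denote
$\frac{\xi+j}{nB}\frac{d}{dt}$. Then \eqref{ABk} and \eqref{Z} become
\begin{equation}\label{jdot}
  \dot j=c_1\xi^2+c_2j\xi+j\Lambda(j,m),\qquad
  \dot m=2m\big(j(m+\eps)-\theta\xi^2\big),\qquad \dot\xi=-\xi R,
\end{equation}
where
\begin{gather*}
  c_1:=1-\theta-(1+3\theta)j,\qquad c_2:=2(1-j)-2\theta(1+j)-4\eps,\\
  \Lambda(j,m):=j(1-j-4\eps)-(1-j)(m+\eps),\\
  R:=(1-j)m+\eps(1+j)+\big(\theta(1+j)+2\eps\big)\xi+2\theta\xi^2.
\end{gather*}
For a parameter $\kappa>0$ we set $\omega:=1+\kappa\xi$ and $\mu:=m/\omega$. Then
\begin{align}
  \dot j&=\omega j\Lambda(j,\mu)+c_1\xi^2+c_3j\xi, &&c_3:=c_2-\kappa\Lambda(j,0),\notag\\
  \dot\mu/\mu&=2\omega j(\mu+\eps)+\xi\Gamma/\omega, &&\Gamma:=\kappa(1-j)(m+\eps)+c_4\xi, \label{mudot}
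\end{align}
with $c_4:=\kappa\theta(1+j)+2\kappa\eps-2\theta-2\kappa^2\eps j$.

At $t=0$ the functions $j$ and $\mu$ are smooth and even, with $\mu(0)>0$. From \eqref{kint} we get
$j(0)=\frac{p-1}{p+3}$. In case $p=2$ we need one more term. We write $\delta:=j-\frac15$ and
$\mu_*:=\frac15-2\eps$, so that
\begin{equation}\label{p2}
  c_1=-\tfrac52\delta,\qquad c_2=2\mu_*-3\delta,\qquad
  \Lambda(j,m)=\tfrac45(\mu_*-m)+\delta\big(\tfrac35-3\eps+m-\delta\big).
\end{equation}
As $t\to 0$, the product $\xi\delta$ has a finite limit, and $\dot\delta/\xi$ has the same limit. Dividing the
first equation in \eqref{jdot} by $\xi$ we find
\begin{equation}\label{init}
  \lim_{t\to 0}\xi\delta=\tfrac{8}{175}\big(\tfrac52\mu_*-\kappa\mu(0)\big)\qquad(p=2).
\end{equation}

We compare $j$ with $f(\mu)$, where $f$ is nonincreasing, positive on $(0,\mu_1)$, of class $C^1$ on
$(0,\mu_1]$, and zero on $[\mu_1,\infty)$. Put $\mathcal E:=\Lambda(f,\mu)-2\mu(\mu+\eps)f'$ on $(0,\mu_1]$.
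A contact in $(0,t_1)$ has $\mu<\mu_1$, and there
\begin{equation}\label{contact}
  (j-f(\mu))^{\boldsymbol\cdot}=\omega j\mathcal E+c_1\xi^2+c_3j\xi+\mu|f'|\xi\Gamma/\omega.
\end{equation}
The conclusion is always drawn as follows:
\begin{equation}\label{end}
  \text{if $j>f(\mu)$ on $(0,t_1)$ and $\mathcal E(\mu_1)\geq 0$, then }\ \mu(t_1)=\frac{1}{nh_1^2}>\mu_1.
\end{equation}
Clearly $\mu(t_1)\geq\mu_1$. Suppose equality holds. At $t_1$ we have $j'=-N(1-y)/B$ and
$\mu'=\mu N(2(1-y)+\kappa y)/B$, while $\mathcal E(\mu_1)\geq 0$ means $2\mu_1|f'(\mu_1)|\geq 1$. So
$j-f(\mu)$ has a positive left derivative at its zero $t_1$, which is impossible.

In (i)--(iii) we take $\kappa=2$. Then
$$
  c_3=2\big((1-j)^2-\theta(1+j)-\eps(1-3j)\big),\qquad c_4=2\theta j+4\eps(1-2j),
$$
and the last term in \eqref{contact} is nonnegative for $0\leq j\leq\frac13$.

\medskip
{\it Proof of (i).} Let $f=\frac{\mu_1-\mu}{3\mu_1-\mu}$ for $\mu\leq\mu_1$. Then $f<\frac13\leq j(0)$ and
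\begin{equation}\label{defect}
  \mathcal E=f(1-f)\Big((1-9\eps)\big(1-\frac{\mu}{\mu_1}\big)+(1-7\eps-3\mu_1)\frac{\mu}{\mu_1}\Big).
\end{equation}
For $3\mu_1=1-7\eps$ this is nonnegative. At a contact we have $c_1\geq\frac23-2j>0$ and
$c_3\geq 2(\frac13-j)(\frac53-j)>0$. So \eqref{contact} is positive, and \eqref{end} gives the claim.

\medskip
{\it Proof of (ii).} We take the same $f$ with $3\mu_1=1-7\eps+y_1/3$ and suppose $\mu(t_1)\leq\mu_1$. Here
$\theta\leq\frac15$, which implies $c_1,c_3\geq\frac13(1-j)$ for $0\leq j\leq\frac13$. At a contact we obtain
$$
  c_1\xi^2+c_3j\xi\geq\tfrac13(1-j)\,y\,(\xi+j)^2>\tfrac13(1-j)\,y\,j^2\omega.
$$
Since $\theta\leq 2\eps$ we have $N\leq 1+\eps/\mu$. Also $pk\geq pk_1\geq y_1(1+\eps/\mu_1)$, because $k$ is
decreasing. Hence $y\geq y_1\mu/\mu_1$. By \eqref{defect}, $\mathcal E\geq-\frac13j(1-j)y_1\mu/\mu_1$, so
\eqref{contact} is positive. Now \eqref{end} contradicts our assumption. Thus $\mu(t_1)>\mu_1$, and the claim
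follows from $1-7\eps+y_1/3\geq\frac23(1-6\eps)(1+y_1)$.

\medskip
{\it Proof of (iii).} Let $\Delta:=(\mu-\mu_*)_+$ and $f=\frac15-c\Delta^2$ for $\mu\leq\mu_1$, where
$$
  c:=\frac{1}{5\mu_*(\mu_*+\eps)},\qquad \mu_1:=\mu_*+\sqrt{\mu_*(\mu_*+\eps)}.
$$
Initially $j>f(\mu)$; if $\mu(0)\leq\mu_*$ this follows from \eqref{init}. By \eqref{p2} we have
$\mathcal E\geq 0$ for $\mu\leq\mu_*$, and for $\mu_*<\mu\leq\mu_1$
$$
  \mathcal E=c\Delta^2\big(\tfrac45-7\eps+3\Delta-c\Delta^2\big)\geq c\Delta^2\big(\tfrac35-7\eps\big)\geq 0.
$$
At a contact $c_1\geq 0$ and $c_3\geq\frac{2}{25}(1-10\eps)>0$. So \eqref{end} applies. It remains to note that
$\mu_1\geq\frac{3}{14}(1-7\eps)$. This holds for $\eps=0$ and $\eps=\frac1{12}$, and $\mu_1$ is concave in
$\eps$. \qed

\step{Step 4: The pair $(p,q)=(2,9)$}

Now $\eps=\frac1{11}$ and $\mu_*=\frac1{55}$. We take $\kappa=\frac43$ and put $\bar\mu:=\frac{4}{165}$. Let
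$f$ be the solution of
\begin{equation}\label{fODE}
  2\mu(\mu+\eps)f'=\Lambda(f,\mu)
\end{equation}
with $f(\bar\mu)=\frac15$. For $0\leq f\leq\frac15$ we have $\Lambda(f,\mu)\leq\frac45(\mu_*-\mu)$, so $f$
decreases to zero at some $\mu_1>\bar\mu$. We extend it by zero to the right. We first show that
$11h_1^2<1/\mu_1$. Set
$$
  \rho:=55\mu,\qquad \Delta:=\big(\rho-\tfrac{19}{18}\big)_+,\qquad \gamma:=\tfrac16-\tfrac{54}{25}\Delta^2,
$$
so that $\gamma$ vanishes at $\mu=\bar\mu$, where $\rho=\frac43$. We claim that $j$ stays above the continuous
function
$$
  \Phi:=\frac15+\frac{4}{275}\cdot\frac{\gamma}{1+3\xi}\quad(\mu\leq\bar\mu),\qquad\qquad
  \Phi:=f(\mu)\quad(\mu\geq\bar\mu).
$$
Near $t=0$ this is clear if $\mu(0)>\bar\mu$. Otherwise it follows from \eqref{init}, because
$\frac{6}{35}(\frac52-\frac43\rho)-\gamma\geq 0.02-0.23\Delta+2.16\Delta^2>0$. We have
$c_4=\frac{34}{99}j-\frac1{11}$, and therefore
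\begin{equation}\label{Gamma}
  \Gamma\geq\tfrac43(1-j)(\mu+\eps)+\tfrac{14}{45}\delta\xi\qquad\text{if }\mu\geq\mu_*,\ 0\leq j\leq 1.
\end{equation}

At a contact with $\mu>\bar\mu$ we use \eqref{contact}. There $\delta<0$, $\mathcal E=0$,
$\mu|f'|\leq\frac12$ and $c_3\geq\frac{2}{55}-\frac43\cdot\frac{4}{275}>0$. By \eqref{Gamma} the last term is at
least $-\frac{7}{45}|\delta|\xi^2$, while $c_1=\frac52|\delta|$. So \eqref{contact} is positive.

Now consider a contact with $\mu\leq\bar\mu$. If $\mu=\bar\mu$, then $\dot\mu>0$ by \eqref{Gamma}, so the first
formula for $\Phi$ is the relevant one in any case. We have $0\leq\delta\leq 0.0025$. For
$\Psi:=(1+3\xi)\delta-\frac{4}{275}\gamma$, the equations \eqref{jdot} and \eqref{p2} give
\begin{align*}
  \frac{275}{4j}\dot\Psi={}&(1+3\xi)\Big(1-\rho+\big(\tfrac52-\tfrac43\rho\big)\xi\Big)
     +\frac{108}{25}\Delta\frac{\dot\rho}{j}\\
  &+\gamma\Big(\frac{18}{55}-\delta+m-3\xi-\frac{5\xi^2}{2j}-\frac{3\xi R}{j(1+3\xi)}\Big).
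\end{align*}
From $j\geq\frac15$ and $m\leq\bar\mu\omega$ we get
$$
  R/j\leq 5(0.13+0.81\xi+\xi^2)\leq 5(1+3\xi)(0.13+0.42\xi).
$$
So the last bracket is at least $0.324+\rho/55-4.95\xi-18.8\xi^2$. If $\Delta>0$, then \eqref{mudot} and
\eqref{Gamma} yield
$$
  \frac{\dot\rho}{j}\geq\frac{2}{55}\rho(\rho+5)\Big(\omega+\frac{2.6\,\xi}{\omega}\Big).
$$
Here $\frac{108}{25}\cdot\frac{2}{55}\rho(\rho+5)\geq 1+\Delta$, and the last factor is at least
$\max\{1,1+2.5\xi-0.3\xi^2\}$. Altogether $\frac{275}{4j}\dot\Psi\geq C_0+C_1\xi+C_2\xi^2$ with
\begin{align*}
  C_0&=1-\rho+\gamma(0.324+\rho/55)+\Delta+\Delta^2\geq-\tfrac1{18}+0.343\gamma+\Delta^2>0,\\
  C_1&=\tfrac{11}{2}-\tfrac{13}{3}\rho-4.95\gamma+2.5\Delta\geq 0.1-1.84\Delta+10.6\Delta^2>0,\\
  C_2&=\tfrac{15}{2}-4\rho-18.8\gamma-0.3\Delta\geq 0.14-4.3\Delta+40.6\Delta^2>0.
\end{align*}
Hence there is no contact, and the argument for \eqref{end} gives $11h_1^2<1/\mu_1$.
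\medskip

It remains to find the comparison function. Let $\lambda:=7+\sqrt5$ and
$$
  F(w):={}_2F_1\Big(-\frac{3+\sqrt5}{2},\frac{4-\sqrt5}{2};\frac12;w\Big)=\sum_{i\geq 0}F_iw^i.
$$
Then $\psi(\vartheta):=(\sin\vartheta)^{-\lambda}F(\cos^2\vartheta)$ solves
$\psi''+15\cot\vartheta\,\psi'+44\cot^2\vartheta\,\psi=0$ with $\psi'(\pi/2)=0$. Consequently
$$
  z:=-\frac{\psi'}{\psi}=x\Big(\lambda+2(1-w)\frac{F'(w)}{F(w)}\Big),\qquad x=\cot\vartheta,\quad
  w=\cos^2\vartheta,
$$
solves \eqref{R}. It is nonpositive from $x=0$ up to its first pole $x_0$, since $\sin^{15}\vartheta\,\psi'$
is decreasing while $\psi>0$. We have $F_1=-4.618\ldots$, $F_2=4.687\ldots$, $F_3=-1.113\ldots$, and $F_i<0$ for
all $i\geq 3$. Thus $F'<0$ on $[0,0.49]$, and $F\leq 1-4.6w+4.7w^2-1.1w^3<0$ on $[0.49,0.8]$ by convexity of
this cubic. So $x_0$ is the only pole with $w\leq 0.8$.

As a function of $\mu=1/(11x^2)$, the quantity $\hat f:=1-z/(11x)$ solves \eqref{fODE}. The point $\bar\mu$
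corresponds to $w=\frac{15}{19}$. There the terms $F_iw^i$, $i=1,\dots,12$, are, up to errors below $10^{-6}$,
$$
\begin{array}{rrrrrr}
  -3.645816,&2.921532,&-0.547757,&-0.045801,&-0.010842,&-0.003634,\\
  -0.001468,&-0.000667,&-0.000329,&-0.000172,&-0.000095,&-0.000054.
\end{array}
$$
All later terms are negative, so $F<-0.335$ and $wF'<0.273$. Therefore
$$
  \hat f(\bar\mu)<\frac1{11}\Big(4-\sqrt5+\frac{8}{15}\cdot\frac{0.273}{0.335}\Big)<0.1999<f(\bar\mu).
$$
It follows that $\hat f<f$ on $[\bar\mu,\mu_1]$ as long as $x>x_0$. Since $\hat f'<0$ at every zero of $\hat f$,
we have $z>11x$ wherever $x>x_0$ and $\mu\geq\mu_1$. So $z$ is a comparison function of some range $x_1$ with
$11x_1^2\geq 1/\mu_1$. This completes the proof of Proposition~\ref{first}. \qed

\step{Step 5: There is no second zero if $p\leq q$}

Suppose that Proposition \ref{key} fails, and let $t_3\leq t_m$ be the second zero of $D$. On $(t_1,t_3)$ we
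have $D<0$, $H>0$ and $N>0$, so $a^pb^qk$ is strictly decreasing. Since $nk(t_3)=-D'(t_3)<0$, the function $k$
has exactly one zero $t_2\in(t_1,t_3)$. On $(t_1,t_2)$ we have $Z>H$, and $Z$ passes from $+\infty$ to
$-\infty$ at $t_2$. Moreover
\begin{equation}\label{goal}
  Z(t_3)=H(t_3)\geq 0,\qquad k'(t_3)\geq 0.
\end{equation}
These facts hold for $p>q$ as well.

Let now $p\leq q$, and let $z$ be a comparison function of range $x_1>h_1$ with pole $x_0$. We set
$\nu:=q-p$, $\Pi:=(p+1)(q+1)$ and
$$
  x:=\frac{(p+1)A+(q+1)B}{n+2},\qquad d:=-\frac{D}{n+2}>0,\qquad \hat k:=\frac{k}{n+2}.
$$
Then $A=x-(q+1)d$, $B=x+(p+1)d$ and
\begin{gather*}
  H=nx+\nu d,\qquad N=1+x^2-\nu xd-\Pi d^2,\qquad \hat k(Z-nx)=(N+\nu\hat k)d,\\
  -x'=1+x^2+\Pi d^2+\nu\hat k,\qquad Z'=(Z-nx)(Z-4x)+\nu dZ-4n\nu xd-4n\Pi d^2.
\end{gather*}
Put
$$
  \mathcal M:=-\frac{(Z-nx)(Z-4x)}{1+x^2}\,x'-Z'.
$$
At points where $(Z-4x)k\geq 0$, the formulas above give
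\begin{equation}\label{M}
  \mathcal M\geq 4(n-1)\nu xd+4n\Pi d^2+\frac{(Z-4x)d^2}{1+x^2}\big(\Pi(Z-H)-\nu^2x\big).
\end{equation}
We claim that $\mathcal M>0$ in the following two situations:
$$
  \text{(a)}\quad t\in(t_1,t_2),\ x\geq 0,\qquad\qquad\text{(b)}\quad t\in(t_2,t_3),\ Z\leq 0\leq x.
$$
In case (b) the last term in \eqref{M} is nonnegative. In case (a) it is negative only if
$Z<H+\nu^2x/\Pi$. Since $\nu^2\leq n\Pi/3$, this implies $Z<\frac43nx+\nu d$. The term is then at least
$$
  -\nu xd\,\frac{\frac43n\nu xd+\nu^2d^2}{1+x^2}\geq-\frac43n\,\nu xd\,\frac{\nu xd+\Pi d^2}{1+x^2}
  \geq-\frac43n\,\nu xd,
$$
where we used $N>0$. This proves the claim.

Next we show $x(t_2)<x_0$. On $[t_1,t_2]$ the function $x$ decreases from the value $h_1$, so we may assume
$h_1>x_0$. Then $z(x)-Z>0$ at $t_1$. At a contact with $x>x_0$ its derivative is at least $\mathcal M>0$. As
$Z\to+\infty$ at $t_2$, we conclude $x(t_2)\leq x_0$. In case of equality, $1/Z-1/z(x)$ would be positive
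before $t_2$ and zero at $t_2$. But $(1/z)'(x_0)\geq 1/(1+x_0^2)$, so its derivative at $t_2$ would be at least
$\Pi d^2/(1+x_0^2)>0$, which is impossible.

Choose $\tilde z$ as in \eqref{ztilde} with $x_0'>x(t_2)$. By (b), the inequality $Z<\tilde z(x)$ persists after
$t_2$ as long as $x>0$. In view of \eqref{goal} there is thus a first $t'\in[t_2,t_3)$ with $x(t')\leq 0$, and
$k'(t')<0$. From $t'$ on, as long as $x\leq 0$, we have $A<0<B$. By \eqref{kint} the function
$a^{p+2}b^{q+2}k'$ is then decreasing, so $k'$ stays negative. At a zero of $x$ the inequality $k'=ND-Hk<0$
reads $\nu|\hat k|<N$, and $N\leq 1$ there, so that $x'<0$. Hence $x\leq 0$ on $[t',t_3]$ and $k'(t_3)<0$, in
contradiction to \eqref{goal}.

\step{Step 6: There is no second zero if $p>q$}

Let $t_2,t_3$ be as above. We now write $\nu:=p-q$, $E:=-D$, $\zeta:=k/N$ and
$$
  \sigma:=\frac{A+B}{2}=h+\frac{\nu E}{2n},\qquad x_0^2:=\frac{9}{2n},\qquad u_0:=\frac{x_0^2}{1+y_1}.
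$$
Note that $\sigma\geq 0$ on $[t_1,t_3]$. By Proposition \ref{first}(i), (ii) we have
\begin{equation}\label{k1}
  h_1^2<\frac{nu_0}{n-6},\qquad
  \nu k_1=\frac{\nu}{p}(1+h_1^2)y_1\leq\frac{n-4}{n-2}\cdot\frac{n-4}{n-7}\,y_1\leq\frac{25}{14}y_1.
\end{equation}

Our first aim is $\sigma(t_2)<x_0$. Let $J$ be the set of $t\in[t_1,t_2)$ with $h^2>u_0$. It is empty or an
interval starting at $t_1$. On $J$ we have $E'\leq nk$ and $k'\leq-n\sqrt{u_0}\,k$, hence
\begin{equation}\label{E}
  E\leq k_1/\sqrt{u_0}.
\end{equation}
Since $nu_0\geq\frac94$, we have $qk_1<1+h_1^2<1+nu_0/3<nu_0$. So $A=h-qE/n>0$ on $J$. The equation
$$
  \zeta'=-E-\zeta\big(A(p-1+p\zeta)+B(q-1-q\zeta)\big)
$$
and $\zeta(t_1)=y_1/p$ then show that $\zeta\leq y_1/p$ on $J$.

On $J$ we compare $Z$ with $z(h)=6h^3/(u-u_0)$, where $u=h^2$. By \eqref{k1} we have $Z<z(h)$ at $t_1$ and
$V:=nu_0-(n-6)u>0$ on $J$. Furthermore $3(3u_0-u)-V=(n-9)(u-u_0)\geq 0$. This gives $z'\leq 0$ and, by
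\eqref{Q}, $Q\geq 2V(1-2u_0)$. Equation \eqref{Z} reads
$$
  Z'=(Z-nh)(Z-4h)+\frac{2\nu}{n}E(2H-Z)-\frac{4pq}{n}E^2.
$$
At a contact we have $E=\zeta(Z-H)=\zeta hV/(u-u_0)$ and $2H-Z\leq Z=6hu/(u-u_0)$. With $-h'\geq 1+h^2$ we get
$$
  (z(h)-Z)'>\frac{uV}{(u-u_0)^2}\Big(2-4u_0-\frac{12\nu\zeta u}{n}\Big).
$$
As $\nu\zeta\leq y_1$ and $u/n\leq u_0/3$, the bracket is at least $2-4u_0(1+y_1)=2-18/n\geq 0$. So $Z<z(h)$ on
$J$. Since $Z\to+\infty$ at $t_2$, there is a first $t'\in[t_1,t_2]$ with $h^2\leq u_0$, and \eqref{E} holds at
$t'$. With $r:=(1+y_1)^{-1/2}\in(2^{-1/2},1)$, the estimate \eqref{k1} yields
$$
  \frac{\sigma(t')}{x_0}\leq r+\frac{\nu k_1}{9r}\leq r+\frac{25(1-r^2)}{126r^3}<1,
$$
because $25(1+r)<126r^3$ for these $r$. Finally
$$
  \sigma'=-1-\sigma^2-\tfrac14E^2+\tfrac12\nu k,
$$
and $\nu k\leq\nu k_1<2$ on $[t_1,t_2]$. Hence $\sigma(t_2)\leq\sigma(t')<x_0$.

The number $x_0$ is the pole of the first comparison function in Step 2, so we can choose $\tilde z$ as in
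\eqref{ztilde} with $x_0'>\sigma(t_2)$. On $(t_2,t_3)$ we have $-\sigma'\geq 1+\sigma^2$ and
$$
  Z'=(Z-n\sigma)(Z-4\sigma)+\tfrac12\nu EZ-nE^2.
$$
Since $\tilde z$ is negative and decreasing, $\tilde z(\sigma)-Z$ has positive derivative at a contact. Thus
$Z(t_3)\leq\tilde z(\sigma(t_3))<0$, contradicting \eqref{goal}. Proposition \ref{key} and Theorem \ref{thm1}
are proved. \qed

\section{Proof of Theorem \ref{thm2} and Corollary \ref{cor1}}

Let $(p,q)=(2,8)$ and $0<b_0<b_*$. We use B\"ohm's convergence theorem \cite[Theorem~5.7]{Bo1}, see also
\cite{NW}, according to which the solution approaches the cone solution as $b_0\to 0$. What we need is that, for
every $L>0$,
\begin{equation}\label{conv}
  \sup\{|D(t)|:0\leq h(t)\leq L\}\to 0\qquad\text{as }b_0\to 0.
\end{equation}

\begin{prop}\label{two}
  If $b_0$ is sufficiently small, then $D$ has at least two zeros in $(0,t_m]$.
\end{prop}
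\begin{proof}
  We use the notation of Step 3, where now $\mu_*=0$. By \eqref{init} we have $j<\frac15$ near $t=0$. By
  \eqref{jdot} and \eqref{p2} we have $\dot j=-\frac{4}{25}m<0$ whenever $j=\frac15$. In other words, every
  critical point of $b^8k$ in $(0,t_1)$ would be a strict local maximum. So there is none, and
  \begin{equation}\label{b8k}
    k>0,\qquad k'+8Bk<0\qquad\text{on }(0,t_1).
  \end{equation}

  Suppose that $t_1$ is the only zero of $D$ in $(0,t_m]$ along a sequence $b_0\to 0$. We take
  $\vartheta\in(0,\pi/2]$ with $h=\cot\vartheta$ as the independent variable. By \eqref{conv} and \eqref{hDN},
  $d\vartheta/dt\to 1$ and $A,B\to\cot\vartheta$ locally uniformly. We multiply $(k,D)$ by a positive constant so
  that it has length one at $\vartheta=\pi/2$. Along a subsequence these pairs converge in $C^1_{loc}$ to a
  nontrivial solution $(\bar k,\bar D)$ of
  $$
    \bar k'=\frac{\bar D}{\sin^2\vartheta}-10\cot\vartheta\,\bar k,\qquad
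    \bar D'=-2\cot\vartheta\,\bar D-10\bar k,
  $$
  and $\vartheta(t_1)\to\vartheta_1\in[0,\pi/2]$. Equivalently,
  $\bar k''+14\cot\vartheta\,\bar k'+40\cot^2\vartheta\,\bar k=0$, whose general solution is given by
  \begin{equation}\label{explicit}
    \sin^8\vartheta\;\bar k=\alpha\,(1+4\sin^2\vartheta-8\sin^4\vartheta)+\beta\sin^3\vartheta\cos\vartheta.
  \end{equation}

  If $\vartheta_1>0$, then \eqref{b8k} shows that \eqref{explicit} is nonnegative and nonincreasing on
  $(0,\vartheta_1)$. Nonnegativity means that $\alpha>0$, or that $\alpha=0$ and $\beta>0$. In both cases the
  right side of \eqref{explicit} is strictly increasing near $0$, a contradiction.

  If $\vartheta_1=0$, then $\bar D\leq 0$ on $(0,\pi/2)$. But for $(\alpha,\beta)=(1,0)$ we have
  $$
    \bar D=\frac{\cos\vartheta}{\sin^7\vartheta}\,(2+16\sin^2\vartheta-48\sin^4\vartheta),
  $$
  which vanishes at $\pi/2$ and at one point of $(0,\pi/2)$. By Sturm's separation theorem, $\bar D$ changes
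  sign in $(0,\pi/2)$ for every nontrivial solution. This is again a contradiction.
\end{proof}

{\it Proof of Theorem \ref{thm2}.} We argue by B\"ohm's counting principle, cf.
\cite[Lemmas 4.4 and 4.5]{Bo1}. For $b_0=b_*$ the function $a'b-ab'=abD$ has exactly one zero in a neighbourhood
of $[0,t_m]$, and this zero is simple. By continuous dependence, $D$ has at most one zero in $(0,t_m]$ for $b_0$
slightly below $b_*$. For small $b_0$ it has at least two. All zeros are simple and $a'b-ab'$ is positive at
$t=0$, so their number is locally constant in $b_0$ as long as $D(t_m)\neq 0$. Hence there is $b_0\in(0,b_*)$
with $D(t_m)=H(t_m)=0$, that is $a'(t_m)=b'(t_m)=0$. This solution is symmetric about $t_m$. It satisfies
\eqref{right} with $T=2t_m$ and defines a smooth Einstein metric on $S^3\times M$.

For $X$ tangent to $S^2$ or to $M$, the bivector $\partial_t\wedge X$ is an eigenvector of the curvature operator
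with eigenvalue $1+8k$ or $1-2k$, respectively. Near $t=0$ neither vanishes, because $2k(0)=1+B'(0)>1$. These
bivectors therefore lie in the holonomy algebra, and they generate $\mathfrak{so}(11)$. \qed
\medskip

{\it Proof of Corollary \ref{cor1}.} The problem \eqref{ODE}, \eqref{left}, \eqref{right} depends on $M$ only
through $q$. It has solutions with nonconstant $b$ for $p+q\leq 8$ by \cite[Theorem~3.4]{Bo1}, for $(2,7)$ by
\cite[Theorem A]{Hu} or \cite{Wa}, and for $(2,8)$ by Theorem \ref{thm2}. In all other cases Theorem \ref{thm1}
applies. \qed

\begin{rem}
  Formally setting $m=0$ in \eqref{jdot} gives the Ricci-flat equations. For $(2,8)$ the level $j=\frac15$ is
  invariant under them, and for $(3,6)$ so is the level $j=\frac13$. These two pairs are among the integrable
  cases found by Dancer and Wang \cite{DW}. For $(2,8)$ the invariant level corresponds to the rate
  $\vartheta^{-8}$ in \eqref{explicit}, rather than to the generic rate $\vartheta^{-5}$. The Einstein constant
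  pushes $j$ below this level, and this is the source of the additional zero of $D$.
\end{rem}

\end{document}
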